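\documentclass[11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\DeclareMathOperator{\WP}{WP}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arccot}{arccot}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tb}{\overline{\mathcal{T}}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Cuspidal winding and CAT(0) quotients of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the quotient of the mapping class group of a closed surface by the $k$-th powers of all Dehn twists.
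We prove that it is a CAT(0) group for every $k \geqslant k_0$, where $k_0$ does not depend on the genus.
In geometric terms, the Deligne--Mumford compactification of moduli space becomes a non-positively curved orbifold once its boundary is given order $k$.

The proof compares the Weil--Petersson (WP) metric with a second metric that differs from it only in the cusps.
A WP geodesic can wind arbitrarily many times during a cusp excursion.
We shorten the cusps so that the winding is bounded by an absolute constant, and show that the curvature remains non-positive.
The bound on winding then takes the place of the meridian length condition in the $2\pi$ theorem of Gromov and Thurston.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g \geqslant 2$, with mapping class group $\Mod$ and Teichm\"uller space $\T$.
For $g \geqslant 3$ the group $\Mod$ is not a CAT(0) group, that is, it has no proper cocompact isometric action on a CAT(0) space \cite{KL, Bri}.
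The obstruction comes from the centralisers of Dehn twists.
Killing a large power of every twist is the analogue for $\Mod$ of Dehn filling a cusped hyperbolic manifold, and long fillings of hyperbolic manifolds are non-positively curved by the $2\pi$ theorem \cite{BlH, FM}.
This raises the question of whether long fillings of $\Mod$ are CAT(0) groups.
We show that they are, and that the threshold for being long is the same in every genus.

To state the result, let $\Tb$ be the augmented Teichm\"uller space and let $\Mb = \Tb/\Mod$ be the Deligne--Mumford compactification.
For a simple closed curve $\alpha$, we write $\ell_\alpha$ for its hyperbolic length and $T_\alpha$ for the Dehn twist about it.
For $Z \in \Tb$, let $\sigma(Z)$ be the set of curves with $\ell_\alpha(Z) = 0$.
Given a $\Mod$-invariant assignment of positive integers $k(\alpha)$ to curves, we set
\[
\mathcal{N} = \langle T_\alpha^{k(\alpha)} : \text{all } \alpha \rangle, \hskip 20pt \mathcal{A}_Z = \langle T_\alpha^{k(\alpha)} : \alpha \in \sigma(Z) \rangle .
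\]
The subgroup $\mathcal{N}$ is normal in $\Mod$, and $\mathcal{A}_Z$ is normal of finite index in $\Stab(Z)$.

\begin{theorem}\label{t.main}
There is an absolute constant $k_0$ with the following property.
If $g \geqslant 2$ and $k(\alpha) \geqslant k_0$ for all $\alpha$, then $\Mod/\mathcal{N}$ acts properly and cocompactly by isometries on a proper $\mathrm{CAT}(0)$ space $Y$.
The space $Y$ is a topological manifold of dimension $6g-6$, the quotient is $\Mb$, and the point stabilisers are the groups $\Stab(Z)/\mathcal{A}_Z$.
\end{theorem}

\begin{corollary}\label{c.main}
Suppose that $k(\alpha) \geqslant k_0$ for all $\alpha$. Then
\begin{enumerate}
\item the orbifold given by $\Mb$ with orders $k(\alpha)$ along its boundary is aspherical, and $H^\ast(\Mod/\mathcal{N}; \mathbb{Q}) \cong H^\ast(\Mb; \mathbb{Q})$;
\item the image of $T_\alpha$ has order exactly $k(\alpha)$, and every finite subgroup of $\Mod/\mathcal{N}$ lies in the image of some $\Stab(Z)$.
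\end{enumerate}
\end{corollary}

\subsection{Cuspidal winding:}
Cuspidal winding also appears in the work of Gadre \cite{Gad} on the modular surface.
He compares the WP and hyperbolic metrics, shows that their geodesics part company only in the cusp, and draws global conclusions from the winding numbers of excursions.
A WP excursion that comes within distance $1/D$ of the cusp winds about $D^2$ times \cite{GM}.
We too compare two metrics, but we design the second metric to have the winding that we want.

Near a point $Z \in \Tb$ and for $\alpha \in \sigma(Z)$, let $\theta_\alpha$ be the Fenchel--Nielsen twist about $\alpha$ divided by $\ell_\alpha$.
It is continuous where $\ell_\alpha > 0$. It increases by one under $T_\alpha$ and is invariant under the other twists in $\sigma(Z)$.

\begin{theorem}\label{t.metric}
There are absolute constants $\eps, K > 0$ and a $\Mod$-invariant Riemannian metric $G$ on $\T$ such that
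\begin{enumerate}
\item $G$ is the WP metric wherever the systole is at least $\eps$;
\item the completion of $(\T, G)$ is $\Tb$ with its usual topology, and it is $\mathrm{CAT}(0)$;
\item every $Z \in \Tb$ is the centre of a ball $B$ such that, for each $\alpha \in \sigma(Z)$, the function $\theta_\alpha$ varies by at most $K$ along any geodesic in $B$ on which $\ell_\alpha > 0$.
\end{enumerate}
\end{theorem}

A surface of revolution explains the construction.
Transverse to a boundary stratum the WP metric resembles $dr^2 + r^6 d\theta^2$, where $r \asymp \ell^{1/2}$.
Its cone angle is zero, so no quotient by a power of the twist is CAT(0).
Multiplying $dr^2$ by $r^4$ turns the cusp into a flat cone, and on a cone the winding of geodesics is bounded.
The difficulty in higher dimensions is that the strata are products.
There are many almost flat planes near them, and an error of fixed size would create positive curvature.
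We deal with this by writing both the WP curvature and its correction in terms of a single Green's operator on the surface, and comparing the two before making any approximation.

\subsection{Earlier work:}
The subgroups $\mathcal{N}$ appear in Farb's problem list \cite[Section 2]{Far}.
Take $k$ to be constant.
Funar \cite{Fun} used quantum representations to show that $\Mod/\mathcal{N}$ is infinite for large $k$.
When $k$ is a suitable multiple of an integer depending on $S$, Dahmani \cite{Dah} found a presentation of $\mathcal{N}$, and Dahmani--Hagen--Sisto \cite{DHS} showed that the quotient is acylindrically hyperbolic.
The closest result to ours is due to Behrstock--Hagen--Martin--Sisto \cite{BHMS}, who proved that for such $k$ the quotient is hierarchically hyperbolic.
This does not imply that it is CAT(0), as $\Mod$ itself shows.
Eyssidieux--Funar \cite{EF} studied the quotients as orbifold K\"ahler groups, and Deroin--Eyssidieux \cite{DE} found complex hyperbolic structures related to a few low complexity cases with $k=5$.
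To our knowledge, it was not known for any $g \geqslant 2$ that the quotients for large $k$ are CAT(0).

Modifying the WP metric through the lengths of short curves goes back to McMullen \cite{McM}.
An approximate Clairaut relation for WP geodesics is used in \cite{BMMW, GM}.
The collar calculations below are close in spirit to those of Wolpert \cite{Wol08} and Wolf \cite{Wolf}.

\subsection{Scope:}
We treat only closed surfaces and we do not compute $k_0$.
The metric on $Y$ is Riemannian away from the boundary divisors and has cone singularities along them.
We make no claim that it can be smoothed.

\section{Potentials in a collar}\label{s.collar}

Constants $C, c > 0$ and those implicit in $O(\cdot)$ are absolute unless they carry a subscript.
We write $O(\ell^\infty)$ for a quantity that is $O(\ell^n)$ for every $n$.
The absolute constant $\eps$ is assumed to be small compared with all of these.

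\subsection{Variational formulas:}
A tangent vector at $X \in \T$ is a harmonic Beltrami differential $\mu = \overline{\Phi}/\varrho^2$. Here $\Phi\, d\zeta^2$ is holomorphic and $\varrho^2 |d\zeta|^2$ is the hyperbolic metric.
The corresponding variation of the hyperbolic metric is $2 \re (\Phi\, d\zeta^2)$.
We normalise the WP metric by $\|\mu\|^2 = \int_X |\mu|^2 dA$.

Let $L = 1 - \Delta/2$ and $D = L^{-1}$.
Then $D1 = 1$.
The kernel of $D$ is a sum of translates of the kernel on the hyperbolic plane, so it is at least $c\, e^{-2\,\mathrm{dist}}$.
For a simple closed geodesic $\alpha$, let $\delta_\alpha$ be its arc-length measure.
We set
\[
w_\alpha = D\delta_\alpha, \hskip 20pt W_{\alpha\beta} = \langle w_\alpha, \delta_\beta \rangle,
\]
where $\langle \cdot , \cdot \rangle$ is integration over $X$.
A \emph{source} is a bounded function plus a finite combination of the $\delta_\alpha$.

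Fix a real two-plane $V \subset T_X\T$ with basis $\mu_1, \mu_2$.
For quadratic forms $A, B$ on $V$, put
\[
A \wedge B = \tfrac12 (A_{11}B_{22} + A_{22}B_{11}) - A_{12}B_{12}, \hskip 15pt \text{so that } A \wedge A = \det A.
\]
If $A, B \geqslant 0$ then $A \wedge B \geqslant 0$.
It follows that $|A \wedge B| \leqslant A' \wedge B'$ whenever $\pm A \leqslant A'$ and $\pm B \leqslant B'$.
For sources $\nu, \nu'$ with values in quadratic forms, we define the symmetric pairing
\[
\langle \nu \wedge \nu' \rangle = \int_X D\nu \wedge d\nu' .
\]
The two inequalities just stated hold for this pairing too, because $D$ has a positive kernel.

Let $m$ be the form-valued function $\mu \mapsto |\mu|^2$ on $X$ and let $\omega = \im(\mu_1 \overline{\mu}_2)$.
Let $\Rm$ denote the sectional curvature of $V$ multiplied by the determinant of the metric on $V$.
In our normalisation, the curvature formula of Tromba and Wolpert \cite{Tro, Wol86} reads
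\begin{equation}\label{e.curv}
-\Rm_{\WP} = \langle m \wedge m \rangle + 3 \langle \omega, D\omega \rangle .
\end{equation}
Write $\mu$ along $\alpha$ in a frame tangent to $\alpha$, and let $\partial$ be the derivative in arc-length.
Then $d\ell_\alpha(\mu) = \int_\alpha \re \mu$, and by Wolf \cite[Theorem 1.1]{Wolf}
\begin{equation}\label{e.hess}
\Hess \ell_\alpha = \langle w_\alpha, m \rangle + t_\alpha, \hskip 15pt \text{where } t_\alpha(\mu) = \int_\alpha \im\mu \cdot (1 - \partial^2)^{-1} \im \mu .
\end{equation}
We also use that the WP metric is K\"ahler and that $i\nabla\ell_\alpha$ is a multiple of the twist vector field \cite{Wol82}.
In particular, $d\ell_\beta(i \nabla \ell_\alpha) = 0$ if $\alpha$ and $\beta$ are equal or disjoint.

The next lemma is a form of Riera's formula \cite{Rie}.

\begin{lemma}\label{l.gram}
If $\alpha$ and $\beta$ are equal or disjoint, then $\langle \nabla \ell_\alpha, \nabla \ell_\beta \rangle_{\WP} = W_{\alpha\beta}$.
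\end{lemma}

\begin{proof}
Let $u = w_\beta/2$, let $e$ be the unit tangent to $\beta$, and let $g_X$ be the hyperbolic metric.
Consider the tensor distribution
\[
\Psi = (e \otimes e)\, \delta_\beta - \big( \nabla^2 u - (\Delta u) g_X + u\, g_X \big).
\]
It is trace free because $(2 - \Delta) u = \delta_\beta$.
Both terms are divergence free, because $\beta$ is a geodesic and the curvature is $-1$.
So $\Psi$ is the real part of a holomorphic quadratic differential, and in particular it is smooth.

Let $h$ be the variation of the metric given by $\mu$.
Integration by parts gives $\int_X \langle \Psi, h \rangle = \int_\beta h(e,e) = 2\, d\ell_\beta(\mu)$.
As $|h|^2 = 8|\mu|^2$, the variation given by $\nabla \ell_\beta$ is $4\Psi$.
Away from $\beta$ we have $\Psi = u\, g_X - \nabla^2 u$.
Hence
\[
d\ell_\alpha(\nabla \ell_\beta) = 2 \int_\alpha (u - \partial^2 u) = W_{\alpha\beta}.
\]
When $\alpha = \beta$ we take the limit from one side, where $u$ is smooth up to $\beta$.
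\end{proof}

\subsection{Radial potentials:}
Let $\Sigma$ be the set of simple closed geodesics on $X$ that are shorter than $\eps$.
When we discuss a single $\alpha \in \Sigma$, we often drop the subscript.
By the collar lemma, the collars $\mathcal{C}_\alpha = \{ |s| \leqslant 1/\ell,\ \theta \in \mathbb{R}/\mathbb{Z} \}$ with metric
\[
\frac{ds^2}{1+s^2} + \ell^2 (1+s^2)\, d\theta^2
\]
are embedded and disjoint.
The area element is $\ell\, ds\, d\theta$.
We set $R = \ell^{-1/2}$, and define the \emph{inner collar} and the \emph{shell} by
\[
I_\alpha = \{ |s| \leqslant R \}, \hskip 20pt A_\alpha = \{ 2R \leqslant |s| \leqslant 3R \}.
\]
On functions of $s$ we have $Lv = v - \frac12 ((1+s^2) v')'$, with homogeneous solutions $s$ and $b(s) = 1 + s \arctan s$.
If $v$ is even and has a corner at $s = 0$, then $Lv$ acquires the term $-v'(0^+) \delta_\alpha$.
Thus, on the complete cylinder,
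\[
w_0(s) = \frac{2}{\pi} \big( 1 - |s| \arccot |s| \big) \hskip 10pt \text{solves } Lw_0 = \delta_\alpha .
\]
Note that $w_0(s) \asymp (1+s^2)^{-1}$.

\begin{lemma}\label{l.green}
For $\alpha \in \Sigma$, we have $w_0 \leqslant w_\alpha \leqslant w_0 + C\ell^2$ on $\mathcal{C}_\alpha$ and $w_\alpha \leqslant C\ell^2$ elsewhere. Moreover,
\[
\frac{2\ell}{\pi} \leqslant W_{\alpha\alpha} \leqslant \frac{2\ell}{\pi} + C \ell^4, \hskip 20pt \sum_{\beta \in \Sigma \setminus \{\alpha\}} \frac{W_{\alpha\beta}}{\ell_\beta} \leqslant C \ell_\alpha^2 .
\]
\end{lemma}

\begin{proof}
The lift of $w_\alpha$ to the universal cover is a sum of translates of $w_0$, which gives the lower bounds.
Let $\chi$ be a standard cut-off that falls from one to zero on $1/(2\ell) \leqslant |s| \leqslant 1/\ell$.
Then $w_\alpha = \chi w_0 + Df_\alpha$, where $f_\alpha = O(\ell^2)$ is supported in that region.
As $D1 = 1$, the pointwise upper bounds follow.
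Next,
\[
W_{\alpha\alpha} = 2\ell/\pi + \langle w_\alpha, f_\alpha \rangle = 2\ell/\pi + O(\ell^4),
\]
and $W_{\alpha\beta} = \langle f_\alpha, Df_\beta \rangle$ for $\beta \neq \alpha$.
The $f_\beta$ have disjoint supports, so $\sum_\beta f_\beta/\ell_\beta$ is bounded.
This gives the last inequality.
\end{proof}

Suppose that $f \geqslant 0$ is an even function of $s$ supported in $I_\alpha$.
For $0 \leqslant s \leqslant R$, define
\[
v_f(s) = -2 \int_s^R \big( u\, b(s) - s\, b(u) \big) f(u)\, du, \hskip 20pt \lambda_f = 2\int_0^R b f\, du .
\]
We extend $v_f$ evenly, and by zero outside $I_\alpha$.
As $b(s)/s$ is decreasing, $v_f \leqslant 0$.
Differentiation shows that
\begin{equation}\label{e.sweep}
f = Lv_f + \lambda_f \delta_\alpha, \hskip 15pt \text{that is,} \hskip 15pt Df = v_f + \lambda_f w_\alpha .
\end{equation}
In particular, $D\one_{I_\alpha} \leqslant C\ell^{-1} w_\alpha$ on all of $X$.

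We mostly need the case of $\varphi = (1+s^2)^{-2} \one_{I_\alpha}$, for which we write simply $v$ and $\lambda$.
With $R = \infty$ the integral gives $v_\infty = \frac12 (1+s^2)^{-1} - \frac{3\pi}{4} w_0$, and we have $v_\infty \leqslant v \leqslant 0$.
We record the integrals over $\mathbb{R}$
\begin{equation}\label{e.integrals}
\int \frac{b\, ds}{(1+s^2)^2} = \frac{3\pi}{4}, \hskip 8pt \int \frac{|s|\, ds}{(1+s^2)^2} = 1, \hskip 8pt \int \frac{w_0\, ds}{(1+s^2)^2} = \frac12, \hskip 8pt \int \frac{ds}{(1+s^2)^3} = \frac{3\pi}{8}.
\end{equation}
Since $R^{-2} = \ell$, they imply
\begin{equation}\label{e.constants}
\lambda = \frac{3\pi}{4} + O(\ell), \hskip 12pt v(0) = -1 + O(\ell), \hskip 12pt \langle v, \varphi \rangle \geqslant -\frac{3\pi}{16} \ell, \hskip 12pt |v| \leqslant C.
\end{equation}

\subsection{Fourier modes:}
Let $y = \arctan(s)/\ell$.
Then $\zeta = \theta + iy$ is a conformal co-ordinate on the collar, with $\varrho = \ell \sqrt{1+s^2}$.
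Separating the constant Fourier mode of $\Phi$, we write
\[
\mu = \frac{\rho_\alpha + i \tau_\alpha}{1+s^2} + n_\alpha ,
\]
where $n_\alpha$ has mean zero on every circle $\{ s = \text{constant} \}$.
We regard $\rho_\alpha$ and $\tau_\alpha$ as linear forms in $\mu$.
Note that $d\ell_\alpha = \ell_\alpha \rho_\alpha$.
We define the quadratic forms
\[
e_\alpha = \rho_\alpha^2 + \tau_\alpha^2, \hskip 15pt N_\alpha = \int_{A_\alpha} m\, dA, \hskip 15pt E_\alpha = e_\alpha + N_\alpha ,
\]
and note that $\rho^2 \wedge e = \rho^2 \wedge \tau^2 = \frac12 \det e$.

\begin{lemma}\label{l.fourier}
We have $\sup_{I_\alpha} |n_\alpha|^2 \leqslant O(\ell^\infty) \int_{A_\alpha} |n_\alpha|^2 \leqslant O(\ell^\infty) N_\alpha$. The same bound holds for the form $t_\alpha - \ell\tau^2$, which is non-negative.
\end{lemma}

\begin{proof}
Write $\Phi = \sum \Phi_j e^{2\pi i j \zeta}$.
On the shell $\varrho \leqslant 1$, and each half of the shell has $y$-width at least one.
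By Parseval's identity on the half where the $j$-th mode is large,
\[
|\Phi_j|^2 e^{4\pi |j|\, y(2R)} \leqslant \int_{A_\alpha} |n_\alpha|^2 \hskip 15pt \text{for } j \neq 0.
\]
The first claim follows, since $y(2R) - y(R) \geqslant c\,\ell^{-1/2}$ and $\varrho \geqslant \ell$.
For the second, note that $(1 - \partial^2)^{-1}$ fixes constants and is a positive contraction on functions of mean zero.
\end{proof}

\section{Shortening the cusps}\label{s.curvature}

Let $\kappa$ be a smooth function on $(0,\infty)$ such that
\begin{itemize}
\item $\kappa = 0$ on $[\eps, \infty)$ and $\kappa > 0$ on $[\eps/2, \eps)$, and
\item $0 \leqslant \kappa(\ell) \leqslant 2 - \sqrt{\ell}$ on $(0, \eps)$.
\end{itemize}
We call $\psi(\ell) = \exp( -\int_\ell^\infty \kappa(u)\, du/u )$ a \emph{profile}.
It satisfies $\ell\psi' = \kappa\psi$, and $\ell^2/\eps^2 \leqslant \psi < 1$ on $(0,\eps)$.
We define
\begin{equation}\label{e.metric}
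G_\psi = G_{\WP} - \sum_\alpha a(\ell_\alpha)\, d\ell_\alpha^2, \hskip 20pt a(\ell) = \frac{\pi (1 - \psi(\ell))}{2\ell} .
\end{equation}
The sum is over all simple closed curves.
It is locally finite and $\Mod$-invariant, and only the curves in $\Sigma$ contribute.
We write $\|\cdot\|_\psi$ for the associated norm.
All estimates in this section are uniform in the profile.

\begin{lemma}\label{l.norm}
Let $\|\mu\|_\ast^2 = \int_{X \setminus \bigcup \mathcal{C}_\alpha} |\mu|^2 + \sum_\alpha \int_{\mathcal{C}_\alpha} |n_\alpha|^2$. Then
\[
\|\mu\|_\psi^2 \geqslant \|\mu\|_\ast^2 + \sum_{\alpha \in \Sigma} \ell_\alpha \big( \psi(\ell_\alpha) \rho_\alpha^2 + \tau_\alpha^2 \big).
\]
In particular, $G_\psi$ is a Riemannian metric, and it is bi-Lipschitz to $G_{\WP}$ if $\inf \psi > 0$.
On the $\delta$-thick part of $X$, the differential $\mu$ and each of its derivatives is at most $C_\delta \|\mu\|_\psi$.
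\end{lemma}

\begin{proof}
By orthogonality of Fourier modes, $\|\mu\|^2 = \|\mu\|_\ast^2 + \sum (\pi/2 - O(\ell^3))\, \ell e$.
We subtract $\sum \frac{\pi}{2} (1-\psi) \ell \rho^2$ and use $\psi \geqslant \ell^2/\eps^2$ to get the inequality.
On the $\delta$-thick part of a collar, the squared modulus of the constant mode is at most $C_\delta \ell^4 e \leqslant C_\delta \ell \psi e$.
This bounds the $L^2$ norm of $\mu$ on thick parts, and Cauchy's estimates give the rest.
\end{proof}

\subsection{The Gauss equation:}
We work at a point where no curve has length exactly $\eps$.
Such points are dense, so the final inequalities hold everywhere by continuity.
Let $a$ be the diagonal matrix with entries $a_\alpha = a(\ell_\alpha)$ for $\alpha \in \Sigma$, and let $F' = \sqrt{a(\ell)}$.

Locally, $G_\psi$ is the metric induced on the graph of $(F(\ell_\alpha))_{\alpha \in \Sigma}$ in $\T \times \mathbb{R}^\Sigma$, where $\mathbb{R}^\Sigma$ is flat and negative definite.
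The normal space is spanned by the vectors $(\nabla F(\ell_\alpha), \partial_\alpha)$.
By Lemma \ref{l.gram}, their Gram matrix is $a^{1/2} W a^{1/2} - 1$, and by Lemma \ref{l.norm} it is negative definite.
Hence the series
\[
Q = (a^{-1} - W)^{-1} = a + aWa + aWaWa + \cdots
\]
converges, and $Q$ has non-negative entries.
Put $H_\alpha = \Hess \ell_\alpha + (a'/2a)\, d\ell_\alpha^2$.
The second fundamental form of the graph has $\T$-component $\sum (QH)_\alpha \nabla \ell_\alpha$.
So the Gauss equation and the equation for a $G_\psi$-geodesic $\gamma$ are
\begin{equation}\label{e.gauss}
-\Rm_\psi = -\Rm_{\WP} + \sum_{\alpha, \beta} Q_{\alpha\beta}\, H_\alpha \wedge H_\beta, \hskip 20pt \nabla^{\WP}_{\dot\gamma} \dot\gamma = \sum_\alpha (QH)_\alpha(\dot\gamma)\, \nabla \ell_\alpha .
\end{equation}

The entries of $Q$ are large and the forms $H_\alpha$ are indefinite.
We now split off a part of $H$ on which $Q$ can be inverted exactly.
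By Lemma \ref{l.green},
\[
\tilde\psi_\alpha := 1 - a_\alpha W_{\alpha\alpha} \hskip 10pt \text{satisfies} \hskip 10pt \psi - C\ell^3 \leqslant \tilde\psi_\alpha \leqslant \psi .
\]
Define
\begin{gather*}
\eta_\alpha = \frac{\pi}{4} \tilde\kappa_\alpha \rho_\alpha^2, \hskip 15pt \text{where } \frac{\pi}{4} \tilde\kappa_\alpha = \frac{\pi\kappa\psi/4 + a\ell^5}{\tilde\psi_\alpha}, \\
h_\alpha = \Hess \ell_\alpha - \Big( \frac{\ell_\alpha}{2} - \ell_\alpha^5 \Big) \rho_\alpha^2 - \sum_{\beta \neq \alpha} W_{\alpha\beta}\, \eta_\beta .
\end{gather*}
Then $\tilde\kappa = \kappa + O(\ell)$ and $0 \leqslant \tilde\kappa \leqslant 2 - \frac12 \sqrt{\ell}$.
Since $(a'/2a)\ell^2 = -\ell/2 - \pi\kappa\psi/(4a)$, we have the exact identity
\begin{equation}\label{e.split}
H = h - Q^{-1} \eta .
\end{equation}
We also write $\eta$ for the source $\sum \eta_\alpha \delta_\alpha$.
Using (\ref{e.hess}) and $\rho_\alpha^2 \wedge \rho_\alpha^2 = 0$, we find
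\[
\sum_{\alpha,\beta} (Q^{-1})_{\alpha\beta}\, \eta_\alpha \wedge \eta_\beta = -\langle \eta \wedge \eta \rangle, \hskip 15pt
\sum_\alpha \eta_\alpha \wedge h_\alpha = \langle \eta \wedge m \rangle + \sum_\alpha \eta_\alpha \wedge t_\alpha - \langle \eta \wedge \eta \rangle .
\]
Substituting these and (\ref{e.curv}) in the Gauss equation gives
\begin{equation}\label{e.exact}
-\Rm_\psi = \langle (m - \eta) \wedge (m - \eta) \rangle + 3 \langle \omega, D\omega \rangle - 2\sum_\alpha \eta_\alpha \wedge t_\alpha + \sum_{\alpha,\beta} Q_{\alpha\beta}\, h_\alpha \wedge h_\beta .
\end{equation}
We will show that the last term is non-negative, and that so is the sum of the first three.

\subsection{Replacing collars by charges:}
By (\ref{e.sweep}), the source $e\varphi$ has the same potential outside $I_\alpha$ as $\lambda e\, \delta_\alpha$.
This suggests the definitions
\[
q_\alpha = \lambda e_\alpha - \eta_\alpha, \hskip 15pt \hat m = m \one_{X \setminus \bigcup I_\alpha} + \sum_\alpha q_\alpha \delta_\alpha, \hskip 15pt \hat m_\alpha = m\one_{A_\alpha} + q_\alpha \delta_\alpha .
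\]
As $\lambda$ is close to $3\pi/4$ and $\eta_\alpha \leqslant \pi e_\alpha/2$, we have $q_\alpha \geqslant e_\alpha/2$.
Thus $\hat m \geqslant \sum \hat m_\alpha \geqslant 0$.
Let $\nu_\alpha = (m - e_\alpha\varphi) \one_{I_\alpha}$. Then
\begin{equation}\label{e.decompose}
m - \eta = \hat m + \sum_\alpha e_\alpha Lv_\alpha + \sum_\alpha \nu_\alpha .
\end{equation}
By Lemma \ref{l.fourier}, $\pm \nu_\alpha \leqslant \nu_\alpha^+$ for a source of the form $\nu_\alpha^+ = O(\ell^\infty) E_\alpha \one_{I_\alpha}$.

\begin{lemma}\label{l.dominate}
At every point of $X$,
\[
D(m\one_{A_\alpha}) \geqslant c\,\ell N_\alpha w_\alpha, \hskip 15pt D\nu_\alpha^+ \leqslant O(\ell^\infty) E_\alpha w_\alpha \leqslant O(\ell^\infty) D\hat m_\alpha .
\]
Moreover, $\langle \hat m_\alpha \wedge \hat m_\alpha \rangle \geqslant c\,\ell^3 \det E_\alpha$.
\end{lemma}

\begin{proof}
A point of $\alpha$ and a point of the shell are at most $\log R + C$ apart, so the kernel of $D$ between them is at least $c\ell$.
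Since $w_\alpha \leqslant C$, the first inequality holds on $\alpha$.
Since $Lw_\alpha = 0$ off $\alpha$, it holds everywhere by the maximum principle.
It follows that $D\hat m_\alpha \geqslant c\ell E_\alpha w_\alpha$.
Together with $D\one_{I_\alpha} \leqslant C\ell^{-1} w_\alpha$, this gives the bounds on $D\nu_\alpha^+$.
Finally,
\[
\langle \hat m_\alpha \wedge \hat m_\alpha \rangle \geqslant c\ell\, E_\alpha \wedge \langle D\hat m_\alpha, \delta_\alpha \rangle \geqslant c^2 \ell^2 W_{\alpha\alpha} \det E_\alpha . \qedhere
\]
\end{proof}

\begin{lemma}\label{l.h}
For $\alpha \in \Sigma$ we have $\ell \tau_\alpha^2 \leqslant h_\alpha \leqslant C\ell\, (\tau_\alpha^2 + \|\cdot\|^2)$.
\end{lemma}

\begin{proof}
We estimate $\langle w_\alpha, m \rangle$ one collar at a time.
By Lemma \ref{l.green}, orthogonality of Fourier modes and (\ref{e.integrals}), the collar $\mathcal{C}_\alpha$ contributes at least $(1/2 - O(\ell^5))\, \ell e_\alpha$.

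Now let $\beta \neq \alpha$.
Outside $I_\beta$, equation (\ref{e.sweep}) and Lemma \ref{l.dominate} give
\[
D(m \one_{I_\beta \cup A_\beta}) \geqslant \big( \lambda e_\beta - O(\ell_\beta^\infty) E_\beta + c\ell_\beta N_\beta \big) w_\beta \geqslant \frac{\pi}{2} e_\beta w_\beta \geqslant \eta_\beta w_\beta .
\]
Integrating over $\alpha$, we see that $\mathcal{C}_\beta$ contributes at least $W_{\alpha\beta} \eta_\beta$.
As $t_\alpha \geqslant \ell\tau_\alpha^2$, the lower bound follows.

For the upper bound, Lemma \ref{l.green} gives
\[
\langle w_\alpha, m \rangle \leqslant \frac{\ell e_\alpha}{2} + \int_{\mathcal{C}_\alpha} w_0 |n_\alpha|^2 + C\ell^2 \|\mu\|^2 .
\]
The integral is at most $C\ell \|\mu\|^2$, by Lemma \ref{l.fourier} on $I_\alpha$ and because $w_0 \leqslant C\ell$ outside $I_\alpha$.
The term $\ell\rho^2/2$ cancels in $h_\alpha$, we have $\ell\rho^2 \leqslant \|\mu\|^2$, and Lemma \ref{l.fourier} bounds $t_\alpha$.
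\end{proof}

\begin{proposition}\label{p.curvature}
For every profile $\psi$, the sectional curvature of $G_\psi$ is non-positive.
\end{proposition}

\begin{proof}
The last term of (\ref{e.exact}) is non-negative by Lemma \ref{l.h}.
We estimate the other three.
Let $J_\alpha = \langle \hat m_\alpha \wedge \hat m \rangle$.
Then $\langle \hat m \wedge \hat m \rangle \geqslant \sum J_\alpha$.
By Lemma \ref{l.dominate}, any error of size $O(\ell_\alpha^\infty) \det E_\alpha$ is $O(\ell_\alpha^\infty) J_\alpha$.
Keeping only the charge on $\alpha$, we also have
\begin{equation}\label{e.J}
J_\alpha \geqslant W_{\alpha\alpha} \det q_\alpha \geqslant \frac{2\ell}{\pi} \lambda \Big( \lambda - \frac{\pi\tilde\kappa}{4} \Big) \det e = \Big( \frac{3\pi}{8} (3 - \tilde\kappa) + O(\ell) \Big) \ell \det e .
\end{equation}

\smallskip
\emph{The first term.}
We expand using (\ref{e.decompose}), beginning with the terms that contain $\nu_\alpha$.
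By Lemma \ref{l.dominate},
\[
|\langle \nu_\alpha \wedge \hat m \rangle| \leqslant \langle \nu_\alpha^+ \wedge \hat m \rangle \leqslant O(\ell_\alpha^\infty) J_\alpha .
\]
The same bound holds for $\langle \nu_\alpha \wedge \sum_\beta \nu_\beta \rangle$, because $\sum_\beta D\nu_\beta^+ \leqslant D\hat m$.
The potential of $e_\beta Lv_\beta$ is $e_\beta v_\beta$, which is supported in $I_\beta$.
So this source pairs with $\nu_\alpha$ only when $\beta = \alpha$, and the pairing is then $O(\ell_\alpha^\infty) \det E_\alpha$.

For the same reason, the remaining terms add up to $\langle \hat m \wedge \hat m \rangle$ plus the sum over $\alpha$ of
\[
2\ell v(0)\, q \wedge e + \langle v, Lv \rangle \det e .
\]
Here $q \wedge e = (\lambda - \pi\tilde\kappa/8) \det e$ and $\langle v, Lv \rangle = \langle v, \varphi \rangle - \lambda\ell v(0)$.
By (\ref{e.constants}), this expression is at least
\begin{equation}\label{e.first}
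\Big( -\frac{15\pi}{16} + \frac{\pi\tilde\kappa}{4} - O(\ell) \Big) \ell \det e .
\end{equation}

\smallskip
\emph{The second term.}
For any test function $f$ we have $\langle \omega, D\omega \rangle \geqslant 2\langle f, \omega \rangle - \langle f, Lf \rangle$.
Let $o_\alpha$ be the value of $\tau_\alpha(\mu_1) \rho_\alpha(\mu_2) - \rho_\alpha(\mu_1) \tau_\alpha(\mu_2)$, so that $o_\alpha^2 = \det e_\alpha$.
Take $f = \sum o_\alpha u_\alpha$, where
\[
u_\alpha = \frac12 \Big( \frac{1}{1+s^2} - \frac{1}{1+R^2} \Big) \one_{I_\alpha}.
\]
On the complete cylinder $L\big(\frac12 (1+s^2)^{-1}\big) = (1+s^2)^{-2}$, and truncation lowers the energy.
So (\ref{e.integrals}) gives
\[
\langle u_\alpha, Lu_\alpha \rangle \leqslant \frac{3\pi}{16}\ell, \hskip 20pt \langle u_\alpha, \varphi \rangle = \Big( \frac{3\pi}{16} + O(\ell) \Big) \ell .
\]
On $I_\alpha$ we have $\omega = o_\alpha \varphi + O(\ell^\infty) (\det E_\alpha)^{1/2}$, up to terms with mean zero on every circle.
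Indeed, the part of $\omega$ that is quadratic in $n_\alpha$ has square equal to the determinant of the form $|n_\alpha|^2$.
Therefore
\begin{equation}\label{e.second}
3\langle \omega, D\omega \rangle \geqslant \sum_\alpha \Big[ \Big( \frac{9\pi}{16} - O(\ell) \Big) \ell \det e - O(\ell^\infty) \det E \Big].
\end{equation}

\smallskip
\emph{The third term.}
By Lemma \ref{l.fourier},
\begin{equation}\label{e.third}
-2\eta_\alpha \wedge t_\alpha \geqslant -\frac{\pi\tilde\kappa}{4} \ell \det e - O(\ell^\infty) \det E .
\end{equation}

Adding (\ref{e.first}), (\ref{e.second}) and (\ref{e.third}), and then using (\ref{e.J}), we obtain
\begin{align*}
-\Rm_\psi &\geqslant \sum_\alpha \Big[ (1 - O(\ell^\infty)) J_\alpha - \Big( \frac{3\pi}{8} + O(\ell) \Big) \ell \det e \Big] \\
&\geqslant \frac{3\pi}{8} \sum_\alpha \big( 2 - \tilde\kappa - O(\ell) \big) \ell \det e .
\end{align*}
This is non-negative, since $2 - \tilde\kappa \geqslant \frac12 \sqrt{\ell}$.
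\end{proof}

No constant above depends on the number of short curves.
This is the reason that $k_0$ does not depend on the genus.

\section{Winding during excursions}\label{s.winding}

We recall some standard facts from \cite{Mas, Wol03, Yam}.
The WP completion of $\T$ is $\Tb$. It is CAT(0) and it contains $\T$ as a convex subset.
Fix $Z \in \Tb$, let $\sigma = \sigma(Z)$, and extend $\sigma$ to a pants decomposition.
The point $Z$ has a basis of neighbourhoods $U$ defined by two kinds of conditions:
\begin{itemize}
\item $\ell_\alpha$ is small for each $\alpha \in \sigma$;
\item the lengths of a fixed finite set of curves, disjoint from $\sigma$ and not in $\sigma$, are close to their values at $Z$.
\end{itemize}
The angles $\theta_\alpha$ for $\alpha \in \sigma$ are unrestricted.
We take $U$ small enough that $\ell_\alpha < \eps/2$ for $\alpha \in \sigma$, and that the Fenchel--Nielsen co-ordinates of the other pants curves range over a compact set.

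Put $x_\alpha = \ell_\alpha^{3/2}$.
By Lemma \ref{l.norm}, $|dx_\alpha| \leqslant C\|\cdot\|_\psi$.
A curve of the second kind stays in a fixed thick part of $X$, so the differential of its length is at most $C_U \|\cdot\|_\psi$ on $U \cap \T$.
Consequently:
\begin{equation}\label{e.escape}
\parbox{0.8\textwidth}{a path from a small enough neighbourhood of $Z$ to the complement of $U$ has $G_\psi$-length at least $c_U$, for every profile $\psi$.}
\end{equation}

\begin{lemma}\label{l.angle}
For $\alpha \in \sigma$, on $U \cap \T$ we have $d\theta_\alpha = \pm \pi \tau_\alpha/\ell_\alpha + O_U(\|\cdot\|_\psi)$.
The sign depends only on orientation conventions.
\end{lemma}

\begin{proof}
Take a path of hyperbolic metrics with derivative $2\re(\Phi\, d\zeta^2)$.
Choose a seam of the pants on each side of $\alpha$.
Let $\theta^+$ and $\theta^-$ be the angular co-ordinates on the collar that vanish on these two seams.
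Their difference is constant on the collar and equals $\pm\theta_\alpha$ modulo a fixed constant.
We use a dot for the derivative along the path at a fixed point of $S$.

Differentiating $\varrho^2 (dy^2 + d\theta^2)$ and taking the off-diagonal entry gives
\[
\varrho^2 (\partial_\theta \dot y + \partial_y \dot\theta^{\pm}) = -2\im\Phi .
\]
So the mean of $\dot\theta^\pm$ over circles has $y$-derivative $2\tau\cos^2(\ell y)$.
The integral of this across the collar is $\pi\tau/\ell + O(\ell^2\tau)$, and $\ell^2|\tau| \leqslant \|\mu\|_\psi$.
It remains to bound $\dot\theta^\pm$ on the circle $s = \pm 1/\ell$.

Consider the adjacent pair of pants, and remove the regions $|s| < 1/(2\ell)$ around its boundary curves in $\sigma$.
What remains ranges over a compact family, once we allow cusps as limits, and it lies in a fixed thick part of $X$.
By Lemma \ref{l.norm}, the metric and its derivatives vary on it at rate $O_U(\|\mu\|_\psi)$.
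Hence so do a suitably normalised developing map on a bounded fundamental domain, and the holonomies $A, B$ of the two boundary curves joined by the seam, with $A$ corresponding to $\alpha$.

The seam lifts to the axis of the traceless matrix $AB - BA$.
Up to sign, the value of $\theta^\pm$ at a point is the time taken by the one-parameter group $\exp(t \log A)$ to carry the point to this axis.
This time is a smooth function of $A$, $B$ and the point, including when $A$ or $B$ is parabolic.
The required bound follows by compactness.
\end{proof}

\subsection{The equations of motion:}
Let $\gamma$ be a unit speed $G_\psi$-geodesic in $U \cap \T$ and let $\alpha \in \sigma$.
We evaluate all forms on $\dot\gamma$, and use primes for derivatives along $\gamma$.
We call $M = \ell_\alpha^2 \tau_\alpha$ the \emph{momentum} of $\gamma$ about $\alpha$.

\begin{lemma}\label{l.motion}
With $x = \ell_\alpha^{3/2}$ and $r = \ell_\alpha^{1/2}$, we have
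\[
|M'| \leqslant x^4, \hskip 20pt x'' \geqslant \frac{3}{2} \frac{x\, \tau_\alpha^2}{\psi(\ell_\alpha)} .
\]
If $\inf\psi > 0$, then we also have $r'' \leqslant C_\psi\, r (1 + \tau_\alpha^2)$.
\end{lemma}

\begin{proof}
Note that $M = -d(\ell^2/2)(i\dot\gamma)$.
By (\ref{e.gauss}), the WP acceleration of $\gamma$ is a combination of the $\nabla\ell_\beta$, and $d\ell_\alpha(i\nabla\ell_\beta) = 0$.
So $M' = -\Hess(\ell^2/2)(\dot\gamma, i\dot\gamma)$.
By (\ref{e.hess}),
\[
\Hess(\ell^2/2) = \ell^2 e + \ell \langle w_\alpha, m \rangle + \ell\, (t_\alpha - \ell\tau^2).
\]
The first two terms are Hermitian, so they vanish on the pair $(\dot\gamma, i\dot\gamma)$.
The third is at most $O(\ell^\infty) \|\cdot\|_\ast^2$ by Lemma \ref{l.fourier}.
As $\|i\dot\gamma\|_\ast = \|\dot\gamma\|_\ast \leqslant 1$, the first inequality follows.

Let $P = (1 + WQ)h = (1 - Wa)^{-1}h$. By Lemma \ref{l.h}, $P \geqslant 0$.
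From (\ref{e.gauss}) and (\ref{e.split}),
\begin{equation}\label{e.radial}
\ell'' = \Hess\ell_\alpha + (WQh)_\alpha - (W\eta)_\alpha = \big( 1 - \kappa + O(\ell) \big) \frac{(\ell')^2}{2\ell} + P_\alpha .
\end{equation}
The definition of $P$ can be written as
\begin{equation}\label{e.P}
\tilde\psi_\alpha P_\alpha = h_\alpha + \sum_{\beta \neq \alpha} W_{\alpha\beta}\, a_\beta P_\beta ,
\end{equation}
and this holds for every curve in $\Sigma$.
Thus $P_\alpha \geqslant \ell\tau^2/\psi$.
As $\kappa \leqslant 2 - \sqrt{\ell}$, we get $\ell'' + (\ell')^2/(2\ell) \geqslant \ell\tau^2/\psi$, which is the second inequality.

Now suppose that $\inf\psi > 0$, so that $\|\dot\gamma\| \leqslant C_\psi$.
By Lemma \ref{l.green}, the sum in (\ref{e.P}) is at most $C\ell_\alpha^2 \max_\beta P_\beta$.
We have $C\ell_\alpha^2 \leqslant \tilde\psi_\alpha/2$ for every curve in $\Sigma$.
So Lemma \ref{l.h} gives first $\max_\beta P_\beta \leqslant C_\psi$, and then $P_\alpha \leqslant C_\psi \ell (1 + \tau^2)$.
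Since $\kappa \geqslant 0$ and $(\ell')^2 \leqslant C_\psi\ell$, equation (\ref{e.radial}) yields
\[
\ell'' - \frac{(\ell')^2}{2\ell} \leqslant C_\psi\, \ell\, (1 + \tau^2).
\]
This is the third inequality.
\end{proof}

\subsection{Two kinds of cusp:}
The next proposition contrasts conical cusps, in which winding is bounded, with WP-like cusps, in which a deep excursion forces a large amount of winding.

\begin{proposition}\label{p.winding}
Let $\gamma$ be a $G_\psi$-geodesic in $U \cap \T$ of length $|\gamma| \leqslant 1$.
\begin{enumerate}
\item Let $\alpha \in \sigma$, and suppose that $\psi(\ell_\alpha) \leqslant 8\ell_\alpha^2/\eps^2$ along $\gamma$. Then $\theta_\alpha$ varies by at most $K_0 + C_U|\gamma|$ along $\gamma$, where $K_0$ is an absolute constant.
\item Suppose that $\inf\psi > 0$ and that the endpoints of $\gamma$ lie in a compact set $\mathcal{K} \subset \T$. Then $\gamma$ lies in a compact subset of $\T$ that depends only on $\mathcal{K}$, $U$ and $\psi$.
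\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\alpha \in \sigma$.
By Lemma \ref{l.motion}, $x$ is convex along $\gamma$.
Let $t_0$ be a time at which it is smallest, and let $x_0, r_0, M_0$ be the values at $t_0$.
As $x$ is monotone on either side of $t_0$, we have $|M - M_0| \leqslant x^4$.
Since $\tau/\ell = M/x^2$, Lemma \ref{l.angle} gives
\begin{equation}\label{e.wind}
\theta_\alpha' = \pm \frac{\pi M_0}{x^2} + O_U(1).
\end{equation}

For (1), we may assume that $M_0 \neq 0$.
At times when $2x^4 \geqslant |M_0|$, we have $|M_0|/x^2 \leqslant 1$.
The remaining times form an interval, which contains $t_0$ if it is non-empty.
On this interval $|M| \geqslant |M_0|/2$.
So Lemma \ref{l.motion} and the hypothesis give $x'' \geqslant c_1^2 M_0^2/x^3$, where $c_1$ is an absolute multiple of $\eps$.
Multiplying by $x'$ and integrating from $t_0$, we obtain
\[
(x')^2 \geqslant c_1^2 M_0^2 (x_0^{-2} - x^{-2}).
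\]
Hence, on either side of $t_0$ within the interval,
\[
\int \frac{|M_0|}{x^2}\, dt \leqslant \frac{1}{c_1} \int_{x_0}^\infty \frac{dx}{x^2 \sqrt{x_0^{-2} - x^{-2}}} = \frac{\pi}{2c_1} .
\]
By (\ref{e.wind}), we may take $K_0 = \pi^2/c_1$.

For (2), we allow constants to depend on $\mathcal{K}$, $U$ and $\psi$.
The net change of $\theta_\alpha$ is bounded, so (\ref{e.wind}) gives $\int |M_0|\, r^{-6} dt \leqslant C$.
By Lemma \ref{l.norm}, $|M_0| \leqslant r_0^3$.
As $r\tau^2 = M^2/r^7$, Lemma \ref{l.motion} gives
\[
r'' \leqslant Cr + Cr_0^2\, |M_0|\, r^{-6} .
\]
If $t_0$ is an endpoint, then $r_0$ is bounded below.
Otherwise $r'(t_0) = 0$, and so $r'(t) \leqslant C\int_{t_0}^t r + Cr_0^2$ for $t > t_0$.
By Gronwall's inequality $r \leqslant Cr_0$ up to the endpoint, and again $r_0$ is bounded below.
Then $\theta_\alpha$ is bounded along $\gamma$ by Lemma \ref{l.angle}.
This holds for every $\alpha \in \sigma$, so all the Fenchel--Nielsen co-ordinates stay in a compact set.
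\end{proof}

\section{The completion}\label{s.completion}

From now on we fix a function $\kappa$ with $\kappa(\ell) = 2 - \sqrt{\ell}$ on $(0, \eps/2]$.
Its profile satisfies $\psi \leqslant 8\ell^2/\eps^2$ on $(0, \eps/2]$, and we set $G = G_\psi$.
Geodesics of $G$ can run into the boundary and out again, so we approximate by metrics for which this does not happen.

For large $j$, let $\kappa_j \leqslant \kappa$ be an increasing sequence of functions as in Section \ref{s.curvature}, with $\kappa_j = \kappa$ on $[1/j, \infty)$ and $\kappa_j = 0$ near zero.
The associated profiles are bounded below.
The associated metrics $G_j$ decrease, and on each compact subset of $\T$ they eventually equal $G$.
By Lemma \ref{l.norm}, the distance $d_j$ of $G_j$ extends to a metric on $\Tb$ that is bi-Lipschitz to the WP distance.

Recall that a geodesic space is CAT(0) if and only if every pair $X', X''$ has a midpoint $X$ such that
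\begin{equation}\label{e.CN}
2d(X, X_1)^2 + \tfrac12 d(X', X'')^2 \leqslant d(X', X_1)^2 + d(X'', X_1)^2 \hskip 10pt \text{for all } X_1 .
\end{equation}

\begin{lemma}\label{l.approx}
The space $(\Tb, d_j)$ is $\mathrm{CAT}(0)$.
\end{lemma}

\begin{proof}
This is a complete, simply connected length space.
By the Cartan--Hadamard theorem \cite[II.4.1]{BH}, it suffices to work near a point $Z$.
Let $B_0$ be the intersection of $\T$ with a WP ball about $Z$.
By (\ref{e.escape}), we may take it so small that any path from $B_0$ whose $G_j$-length is at most the WP diameter of $B_0$ stays in $U$.

Fix $X \in B_0$.
By Proposition \ref{p.curvature}, the exponential map of $G_j$ at $X$ is a local diffeomorphism on its domain, and it does not decrease lengths.
We claim that each WP geodesic from $X$ to a point of $B_0$ lifts through it, starting at the origin.
Indeed, a partial lift is no longer than the WP geodesic.
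So the corresponding $G_j$-geodesics from $X$ lie in $U$.
By Proposition \ref{p.winding}(2), they lie in a fixed compact subset of $\T$, and hence the lift continues to the end.

The endpoints of these lifts define a smooth section $\log_X \colon B_0 \to T_X\T$ of the exponential map, and it does not increase lengths.
For points of $\T$ close enough to $Z$, almost shortest paths between them stay in $B_0$.
For such points it follows that
\[
d_j(X, X') = |\log_X X'|, \hskip 20pt d_j(X', X_1) \geqslant |\log_X X' - \log_X X_1| .
\]
In particular, they are joined by minimising geodesics in $\T$.
If $X$ is the midpoint of such a geodesic from $X'$ to $X''$, then $\log_X X'' = -\log_X X'$.
So (\ref{e.CN}) follows from the parallelogram law.

Inequality (\ref{e.CN}) makes midpoints uniformly continuous in the endpoints.
By density and completeness, it extends to all points of $\Tb$ near $Z$.
\end{proof}

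\subsection*{Proof of Theorem \ref{t.metric}:}
Part (1) is immediate from (\ref{e.metric}).

For (2), let $d = \lim d_j$ on $\Tb$.
On $\T$, this is the distance of $G$.
We have $d \leqslant d_{\WP}$, and by (\ref{e.escape}) each neighbourhood $U$ of $Z$ contains a $d$-ball about $Z$.
So $d$ is a metric and it induces the usual topology.

Next we check completeness.
As $\Mb$ is compact, a tail of any Cauchy sequence can be translated into a small ball contained in some $U$.
The Lipschitz functions $x_\alpha$, for $\alpha \in \sigma$, converge along the sequence.
If $x_\alpha$ has a positive limit, then it is bounded below on short paths between late terms, and $\theta_\alpha$ is bounded by Lemma \ref{l.angle}.
If the limit is zero, then $\theta_\alpha$ plays no role in convergence.
So a subsequence converges in $\Tb$.

The complete space $(\Tb, d)$ has approximate midpoints, because $\T$ is dense.
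It inherits the CAT(0) four-point condition from the metrics $d_j$.
Hence it is CAT(0) by \cite[II.1.11]{BH}.

For (3), let $B$ be the $d$-ball about $Z$ of radius $\delta$.
We choose $\delta$ so that the ball of radius $10\delta$ lies in $U$, and $2\delta \max(1, C_U) \leqslant 1$.
Let $\gamma = [X, X']$ be a geodesic in $B$ on which $\ell_\alpha > 0$.
Geodesics depend continuously on their endpoints, so we may assume that $X, X' \in \T$.
Join them by a path $(X_u)_{u \in [0,1]}$ in $\T$ of $G$-length less than $2\delta$.
For large $j$, this path has the same length in $G_j$.

The $d_j$-geodesics from $X$ to $X_u$ lie in $U$ and vary continuously with $u$.
The set of $u$ for which the geodesic is contained in $\T$ is open, and by Proposition \ref{p.winding}(2) it is closed.
So the $d_j$-geodesic $\gamma_j$ from $X$ to $X'$ is a smooth $G_j$-geodesic in $U \cap \T$.

Since $d \leqslant d_j$ and $d_j(X,X') \to d(X,X')$, the paths $\gamma_j$ converge uniformly to $\gamma$ in the CAT(0) space $(\Tb, d)$.
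In particular, $\ell_\alpha \geqslant 1/j$ along $\gamma_j$ when $j$ is large.
In that range the profile of $G_j$ equals $\psi$, so Proposition \ref{p.winding}(1) applies to $\gamma_j$.
Passing to the limit proves (3) with $K = K_0 + 1$. \qed

\section{Filling}\label{s.filling}

The following lemma turns a bound on winding into a curvature bound for the quotient.

\begin{lemma}\label{l.quotient}
Let $\mathcal{X}$ be a $\mathrm{CAT}(0)$ space and let $T$ be an isometry with fixed set $F$.
Suppose that $\theta \colon \mathcal{X} \setminus F \to \mathbb{R}$ satisfies $\theta \circ T = \theta + k$, and that it varies by at most $K$ along every geodesic that misses $F$.
If $k > 4K$, then $\mathcal{X}/\langle T \rangle$ is $\mathrm{CAT}(0)$, and each of its geodesics is the image of a geodesic in $\mathcal{X}$.
\end{lemma}

\begin{proof}
The quotient metric is $\bar d(p,z) = \inf_n d(p, T^n z)$.
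If $p$ or $z$ lies in $F$, then $\bar d(p,z) = d(p,z)$.
We claim that the same is true whenever $|\theta(p) - \theta(z)| \leqslant k/2 + K$.
Indeed, for $n \neq 0$ we then have $|\theta(p) - \theta(T^n z)| > K$.
So the geodesic $[p, T^n z]$ contains a point $f \in F$, and
\[
d(p, T^n z) = d(p,f) + d(f,z) \geqslant d(p,z).
\]

The infimum is therefore always attained.
So any two points of the quotient are joined by a geodesic $\bar\gamma$ that is the image of a geodesic $\gamma$.
Let $p$ be any point of $\mathcal{X} \setminus F$.
Since $F$ is convex, $\gamma \setminus F$ has at most two components.
We translate each component by its own power of $T$, so that it contains a point where $\theta$ is within $k/2$ of $\theta(p)$.

The result is a path $\gamma'$ that lifts $\bar\gamma$ and has the same length, so it is a geodesic.
By the claim, $\bar d(p, \bar\gamma(t)) = d(p, \gamma'(t))$ for all $t$.
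If $p \in F$, the same identity holds with $\gamma' = \gamma$.
Thus the midpoint of $\bar\gamma$ inherits (\ref{e.CN}) from $\mathcal{X}$, and the quotient is CAT(0).
In particular its geodesics are unique, which gives the last statement.
\end{proof}

\subsection*{Proof of Theorem \ref{t.main}:}
Let $k_0$ be an integer greater than $4K$.
For each $Z \in \Tb$, take a ball $B_Z$ as in Theorem \ref{t.metric}(3).
We take it so small that it is disjoint from its translates by elements outside $\Stab(Z)$.
It is convex, and hence CAT(0).

For $\alpha \in \sigma(Z)$, the fixed set of $T_\alpha^{k(\alpha)}$ in $B_Z$ is $\{ \ell_\alpha = 0 \}$.
We apply Lemma \ref{l.quotient} to these commuting isometries one after another.
At each stage the remaining functions $\theta_\alpha$ descend to the quotient.
They keep their winding bounds, because geodesics lift.
We conclude that $B_Z/\mathcal{A}_Z$ is CAT(0).

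Use $(\ell_\alpha, 2\pi\theta_\alpha/k(\alpha))$ as polar co-ordinates for $\alpha \in \sigma(Z)$, together with the remaining Fenchel--Nielsen co-ordinates.
This identifies $B_Z/\mathcal{A}_Z$ with an open subset of $\mathbb{R}^{6g-6}$.
The finite group $\Stab(Z)/\mathcal{A}_Z$ acts on it by isometries.
For $Z' \in B_Z$, we have $\mathcal{A}_Z \cap \Stab(Z') = \mathcal{A}_{Z'}$.
So these charts are compatible, and the changes of chart are local isometries.
They define a compact orbifold $\mathcal{O}$ with underlying space $\Mb$, which is locally CAT(0) in its charts.

The complement of the boundary in $\mathcal{O}$ is the usual moduli orbifold, with fundamental group $\Mod$.
In the charts, the boundary is a union of co-ordinate subspaces of codimension two, with meridians $T_\alpha^{k(\alpha)}$.
By van Kampen's theorem, $\pi_1(\mathcal{O}) = \Mod/\mathcal{N}$.

We now use Gromov's developability theorem, in the form given in \cite[III.$\mathcal{G}$.2.15]{BH}.
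It says that a connected, complete, Hausdorff groupoid of local isometries of a locally CAT(0) space is equivalent to the action of its fundamental group on a complete CAT(0) space.
It applies to the compact orbifold $\mathcal{O}$.
We obtain a complete CAT(0) space $Y$, locally isometric to the charts, with $\mathcal{O} = Y/\pi_1(\mathcal{O})$.
The space $Y$ is a manifold, so it is locally compact and therefore proper.
The action is proper and cocompact, and the stabilisers are the local groups $\Stab(Z)/\mathcal{A}_Z$. \qed

\subsection*{Proof of Corollary \ref{c.main}:}
The space $Y$ is contractible and the stabilisers are finite, which gives (1).
If $\alpha \in \sigma(Z)$, then $T_\alpha$ acts on the chart at $Z$ as a rotation through $2\pi/k(\alpha)$, and so its image has order $k(\alpha)$.
A finite group of isometries of a complete CAT(0) space fixes a point \cite[II.2.8]{BH}, which gives the rest of (2). \qed

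\end{document}
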